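\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\G}{\mathsf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\PSL}{\mathsf{PSL}_2(\mathbb C)}
\newcommand{\HH}{\mathbf H^3}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}

\title{Kleinian groups of infinite covolume in uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every convex cocompact Kleinian group of infinite covolume is virtually a subgroup of every uniform lattice of $\PSL$. Moreover, the embedding can be induced by a $(1+\eps)$-bi-Lipschitz homeomorphism of hyperbolic space. This is an analogue of the Ehrenpreis conjecture for $3$-manifolds with boundary, and it settles Bowen's perturbation problem for finitely generated Kleinian groups and uniform lattices. We deduce it from a theorem on representations of locally quasiconvex free-by-cyclic groups in semisimple Lie groups. The proof glues almost perfect tiles along families of subtrees of a tree.
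\end{abstract}
\maketitle

\section{Introduction}

We begin with a consequence of our work that involves no constants.

\begin{theo}\label{A}
Let $M$ be a closed hyperbolic $3$-manifold. Let $\Lambda$ be either the fundamental group of a compact hyperbolic $3$-manifold with non-empty totally geodesic boundary, or a finitely generated subgroup of infinite index in the fundamental group of any closed hyperbolic $3$-manifold. Then a finite index subgroup of $\Lambda$ embeds in $\pi_1(M)$.
\end{theo}

Thus, up to abstract commensurability, all closed hyperbolic $3$-manifold groups have the same finitely generated subgroups of infinite index. Theorem \ref{C} below adds that the geometry of $\Lambda$ can be almost preserved.

In \cite{Bowen}, Bowen raised the following problem. Given a lattice $\Gamma$ of a group $\G$ and a subgroup of $\G$, can one move a finite index subgroup of the latter into $\Gamma$ by a small perturbation? For uniform lattices he showed that one can when the subgroup is free. Kahn and Markovic treated closed Fuchsian groups, in $\PSL$ \cite{KM12} and then in $\mathsf{PSL}_2(\mathbb R)$, where the statement is the Ehrenpreis conjecture \cite{KM15}. Nearly Fuchsian surface groups were later found in other lattices by Hamenst\"adt \cite{Ham}, Kahn--Wright \cite{KW}, Kahn--Labourie--Mozes \cite{KLM} and Kahn--Rao \cite{KR}. The result closest to ours is due to Rao \cite{Rao}, who solved the problem for quasi-Fuchsian groups of genus $2$ and uniform lattices of $\PSL$.

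These constructions of surfaces glue pieces along closed curves. The group of a compact hyperbolic $3$-manifold with totally geodesic boundary does not virtually split over a cyclic group, so it cannot be assembled in that way. We know of no earlier example of such a group that virtually embeds in all closed hyperbolic $3$-manifold groups.

\subsection{Approximable representations}
Throughout, $\G$ is a connected semisimple real Lie group with Lie algebra $\g$, and $\Gamma$ is a uniform lattice of $\G$. A left invariant Riemannian metric on $\G$ descends to the closed manifold $Y=\Gamma\backslash\G$. Right translations of $Y$ are Lipschitz and preserve a smooth probability measure $\mu$.

A representation $\rho:\Lambda\to\G$ is \emph{approximable in $\Gamma$} if, for every finite $S\subset\Lambda$ and every $\eps>0$, there are a finite right $\Lambda$-set $X$ and a map $f:X\to Y$ with $\eps$-dense image such that
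\[
d\big(f(xs),f(x)\rho(s)\big)\le\eps\qquad\text{for all }x\in X,\ s\in S .
\]
Such a map yields a perturbation in Bowen's sense (Lemma \ref{elem}). We call $\rho$ \emph{unobstructed} if $H^2(\Lambda';\g_{\operatorname{Ad}\rho})=0$ for every finite index subgroup $\Lambda'$ of $\Lambda$.

A group is \emph{free-by-cyclic} if it maps onto $\mathbb Z$ with free kernel, possibly of infinite rank. A hyperbolic group is \emph{locally quasiconvex} if its finitely generated subgroups are quasiconvex.

\begin{theo}{\sc[Approximation]}\label{B}
Let $\Lambda$ be a non-elementary hyperbolic group which is locally quasiconvex and virtually free-by-cyclic. Then every unobstructed representation of $\Lambda$ in $\G$ is approximable in every uniform lattice of $\G$.
\end{theo}

\subsection{A quantitative subgroup theorem}
Our main result is the following.

\begin{theo}\label{C}
Let $\Lambda<\PSL$ be convex cocompact of infinite covolume, let $\Gamma<\PSL$ be a uniform lattice, and let $\eps>0$. Then there are a finite index subgroup $\Lambda'<\Lambda$ and a $(1+\eps)$-bi-Lipschitz homeomorphism $\Psi$ of $\HH$ such that $\Psi\Lambda'\Psi^{-1}\subset\Gamma$.
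\end{theo}

For every other finitely generated Kleinian group, such a $\Psi$ exists only if $\Lambda'$ is already conjugate into $\Gamma$ by an isometry. Indeed, by tameness and the covering theorem \cite{CG,Canary}, the limit set of $\Psi\Lambda'\Psi^{-1}$ is then the whole sphere, and the boundary map of $\Psi$ is M\"obius by Sullivan's rigidity theorem \cite{Sul}. So Theorem \ref{C} completes the answer to Bowen's problem for finitely generated Kleinian groups and uniform lattices.

In higher rank we obtain the following. For surface groups it is proved in \cite{KLM}.

\begin{theo}\label{D}
Let $\Lambda$ be a non-elementary convex cocompact Kleinian group of infinite covolume. Every uniform lattice of a complex semisimple Lie group of adjoint type contains a Borel Anosov subgroup isomorphic to a finite index subgroup of $\Lambda$.
\end{theo}

We do not treat non-uniform lattices, and we obtain no bound on the index of $\Lambda'$.

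\subsection{A tool: sheets in a tree}
We take our strategy from \cite{KLM}, which builds on \cite{KM12}. One puts a measure on a space of almost perfect building blocks, turns the gluing conditions into a finite linear system with integer coefficients, and glues along an integer solution. A local-to-global argument then gives injectivity.

Our blocks are different. We cut $\Lambda$ into two free groups, which are amalgamated along free groups of arbitrary rank. The first acts on a tree, and the conjugates of the edge groups preserve subtrees, which we call \emph{sheets}. A block, or \emph{tile}, records a position in $Y$ for each sheet through a vertex. We show that the sheets through a vertex can be moved independently while each of them stays rigid. This provides a smooth measure on tiles and a way to cancel small errors exactly. It takes over the roles of exponential mixing and of the flip assumption in \cite{KLM}.

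Several other ideas are borrowed. Correcting an almost balanced measure by a small chain comes from \cite{KM15}. Our umbrellas are named after those of \cite{KW}, which also carry an unwanted boundary back to a region of positive density. Lemma \ref{quot} is a version of the $L^2$-closure of Jaikin-Zapirain \cite{JZ24}, proved here with functions of finite energy in the spirit of \cite{BK}. Lemma \ref{model} adapts Bowen's construction. The final gluing follows the appendix of \cite{Agol}.

\subsection{A guide to the sections}
\begin{enumerate}
\item Section \ref{s:prel} translates approximability into the language of flat connections.
\item Section \ref{s:sheets} splits $\Lambda$ so that its sheets are separated by functions of finite energy.
\item Section \ref{s:flex} turns these functions into actual deformations, on a finite cover.
\item Sections \ref{s:tiles} and \ref{s:bal} solve the gluing equations by a step function.
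\item Section \ref{s:glue} builds a finite cover from this solution.
\item Section \ref{s:wrap} proves Theorems \ref{A} to \ref{D}. The appendix contains two lemmas on functions supported near a diagonal.
\end{enumerate}

\section{Preliminaries: approximability and flat connections}\label{s:prel}

This section collects formal properties of approximability and the criterion by which we shall check it.

\subsection{Elementary properties}
Since right translations are Lipschitz, it suffices to check approximability for one finite generating set $S$.

\begin{lemma}\label{elem}
Let $\Lambda$ be finitely presented and let $\rho:\Lambda\to\G$ be a representation.
\begin{enumerate}
\item If $\rho$ is a limit of approximable representations, it is approximable.
\item If the restriction of $\rho$ to a finite index subgroup is approximable, so is $\rho$.
\item If $\rho$ is approximable, then for every finite $S\subset \Lambda$ and $\eps>0$ there are a finite index subgroup $\Lambda'$, a homomorphism $\theta:\Lambda'\to\Gamma$ and a map $\Phi:\Lambda\to\G$ extending $\theta$ such that
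\[
\Phi(\lambda'\lambda)=\theta(\lambda')\Phi(\lambda),\qquad d\big(\Phi(\lambda s),\Phi(\lambda)\rho(s)\big)\le\eps
\]
for all $\lambda'\in\Lambda'$, $\lambda\in\Lambda$ and $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is clear. For (ii), let $(X',f')$ be data for a finite index subgroup $\Lambda'$. Put $X=X'\times_{\Lambda'}\Lambda$ and $f(x,r)=f'(x)\rho(r)$, where $r$ runs over a fixed transversal containing $1$. If $rs=\lambda'r'$, then $f((x,r)s)=f'(x\lambda')\rho(r')$ is close to $f'(x)\rho(\lambda'r')=f(x,r)\rho(s)$. Only finitely many $\lambda'$ occur.

For (iii), assume that $S$ generates $\Lambda$, and take $(X,f)$ with a very small error. After moving one value of $f$ slightly, $f(x_0)=\Gamma$ for some $x_0$. There is a unique $g(x,s)$ close to $\rho(s)$ with $f(xs)=f(x)g(x,s)$. The product of these elements along a defining relator is close to $1$ and fixes a point of $Y$. Since $Y$ is compact, this product is $1$. So the rules $\Phi(1)=1$ and $\Phi(\lambda s)=\Phi(\lambda)g(x_0\lambda,s)$ define a map with $\Gamma\Phi(\lambda)=f(x_0\lambda)$. Take for $\Lambda'$ the stabilizer of $x_0$.
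\end{proof}

\subsection{Flat connections}\label{flat}
An oriented edge $e$ goes from $e_-$ to $e_+$, and $\bar e$ is its reverse. Let $K$ be a finite connected $2$-complex. A \emph{flat connection} $\omega$ on $K$ assigns an element of $\G$ to each oriented edge, with $\omega(\bar e)=\omega(e)^{-1}$ and with trivial product around each $2$-cell. We write $\omega(\gamma)$ for the product along a path $\gamma$. Every representation of $\pi_1(K)$ is the holonomy of a flat connection.

An \emph{$\eps$-section} on a finite cover of $K$ is a map $f$ from its vertices to $Y$ such that $d(f(e_-)\omega(e),f(e_+))\le\eps$ for every edge $e$. Covers need not be connected. Suppose that for every $\eps$ there is an $\eps$-section sending the fibre $X$ of the base point to an $\eps$-dense set. Then the restrictions to $X$ show that the holonomy of $\omega$ is approximable.

\section{Sheets and split complexes}\label{s:sheets}

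No Lie group appears in this section. Its goal is the Splitting Theorem \ref{split}, which provides the complex on which we shall work. We write $B^0$ and $B^1$ for the sets of vertices and unoriented edges of a graph $B$.

\subsection{Sheets and functions of finite energy}
Let $\pi:C\to B$ be an immersion of finite graphs, with $B$ connected. Let $F=\pi_1(B)$ and let $T$ be the universal cover of $B$. The components of $C\times_BT$ embed in $T$ as subtrees, and we call them \emph{sheets}. Only finitely many sheets contain a given vertex.

Let $\widehat T$ be the contractible $2$-complex obtained from $T$ by coning off each sheet. We denote a sheet and its cone point by the same letter. Let $\mathcal D$ be the space of real functions $\phi$ on the vertices of $\widehat T$ such that $d\phi\in\ell^2$. It is stable under minima and under composition with Lipschitz functions. It contains the indicator function of every vertex of finite valence.

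Let $D$ be the coboundary operator from $\ell^2$ $1$-cochains to $\ell^2$ $2$-cochains of $\widehat T$. It is bounded and $\ker D=d\mathcal D$. The group $F$ acts freely on edges and triangles. Additivity of the von Neumann dimension therefore gives
\begin{equation}\label{index}
\dim_F\ker D-\dim_F(\operatorname{im}D)^\perp=|B^1|+\chi(C).
\end{equation}

\begin{definition}{\sc[Separated immersion]}
Two sheets are \emph{equivalent} if every $\phi\in\mathcal D$ takes the same value on both. The immersion $\pi$ is \emph{separated} if distinct sheets are never equivalent. If $B$ is disconnected, we require this over each component.
\end{definition}

Given a sheet $P$ and finitely many sheets not equivalent to it, some $\phi\in\mathcal D$ equals $1$ on $P$ and $0$ on the others. Indeed, take a minimum of functions with values in $[0,1]$.

We shall also \emph{truncate} functions. Let $e$ be an oriented edge of $T$, let $T^+$ be the side of $e$ containing $e_+$, and let $\phi\in\mathcal D$. Define an $\ell^2$ cochain $\alpha$ as follows. It equals $d\phi$ on the edges of $T^+$ and on the cone edges at vertices of $T^+$. It equals $\phi(e_+)$ on $e$, and it vanishes elsewhere. Then $D\alpha$ is supported on the triangles over $e$, and its value on the triangle with apex $P$ is $\phi(P)$. If $\phi$ vanishes on all sheets containing $e$, then $\alpha=d\phi^+$. Here $\phi^+$ equals $\phi$ on $T^+$ and on the sheets inside $T^+$, and is zero elsewhere.

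\begin{lemma}\label{sep}
Suppose that $\pi$ is separated.
\begin{enumerate}
\item There is $n_0$ such that distinct sheets share at most $n_0$ vertices.
\item Every function on a finite set of vertices of $\widehat T$ extends to an element of $\mathcal D$.
\item The operator $D$ has dense image.
\end{enumerate}
\end{lemma}

\begin{proof}
Each vertex common to $P$ and $P'$ contributes at least $\frac12(\phi(P)-\phi(P'))^2$ to $\|d\phi\|^2$. So $P\cap P'$ is finite. Pairs of intersecting sheets fall into finitely many $F$-orbits, and (i) follows. Item (ii) follows from the remark after the definition, since vertices of $T$ have finite valence. For (iii), let $P$ contain $e$, and choose $\phi$ equal to $1$ on $P$ and to $0$ on the other sheets containing $e$. Then $D\alpha$ is the indicator of a single triangle.
\end{proof}

\subsection{Separated quotients}
A \emph{quotient} of $C$ is a factorization $C\to C'\to B$ of $\pi$ into a surjective graph map and an immersion. Up to isomorphism there are finitely many.

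\begin{lemma}{\sc[Closure]}\label{quot}
The graph $C$ has a separated quotient $C'$ with $\chi(C')\ge\chi(C)$.
\end{lemma}

\begin{proof}
We first show that the union of an equivalence class of sheets is connected. Let $e$ be an edge outside this union. Choose $\phi$ equal to $1$ on the class and to $0$ on the sheets containing $e$. Then $\phi^+$ equals $1$ on the members of the class inside $T^+$, and $0$ on the other members. Hence the whole class lies on one side of $e$, which proves connectedness.

Take the disjoint union of these subtrees, one for each class, and divide by $F$. This is a quotient $C'$ of $C$ whose sheets correspond to the classes. Let $\mathcal D'$ and $D'$ be the associated objects. Every $\phi\in\mathcal D$ induces $\phi'\in\mathcal D'$ with $\|d\phi'\|\le\|d\phi\|$. So $C'$ is separated, and we get a bounded equivariant injection of $\ker D$ into $\ker D'$. By \eqref{index} and Lemma \ref{sep}(iii),
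\[
|B^1|+\chi(C')=\dim_F\ker D'\ge\dim_F\ker D\ge|B^1|+\chi(C).\qedhere
\]
\end{proof}

\subsection{Main result: a separated splitting}

\begin{definition}{\sc[Split complex]}
Let $B,C,Q$ be finite graphs, possibly disconnected. Let $\pi:C\to B$ be a surjective immersion. Let $q:C\to Q$ send vertices to vertices and edges to edge paths, and be $\pi_1$-injective on each component. The double mapping cylinder
\[
K=B\cup_\pi\big(C\times[0,1]\big)\cup_qQ
\]
is a \emph{split complex} if it is connected. It is \emph{separated} if $\pi$ is.
\end{definition}

The complex $K$ has a \emph{vertical edge} from $\pi(c)$ to $q(c)$ for each $c\in C^0$, and a $2$-cell for each edge of $C$. It is aspherical, and the components of $B$ are $\pi_1$-injective. A connected finite cover of a separated split complex is again one, since it has the same sheets.

\begin{theorem}{\sc[Splitting]}\label{split}
Let $\Lambda$ be a non-cyclic, locally quasiconvex, hyperbolic, free-by-cyclic group. Then a finite index subgroup of $\Lambda$ is the fundamental group of a separated split complex in which $B$ has a single vertex.
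\end{theorem}

We use Weidmann's accessibility theorem \cite[Theorem 1]{Wei} in the following form. Consider a minimal graph of groups with no vertex of valence $2$ at which both edge inclusions are onto. Suppose that segments of length greater than $\kappa\ge1$ in its Bass--Serre tree have trivial stabilizer. If its fundamental group has rank $r$, then it has at most $(2\kappa+1)(r-1)$ edges.

\begin{proof}
{\sc First step: a long cyclic cover.}
Let $\psi:\Lambda\to\mathbb Z$ be onto with free kernel, and let $\psi(t)=1$. By Bieri--Strebel \cite{BS}, $\Lambda$ is an HNN extension with stable letter $t$, finitely generated base $F_0\subset\ker\psi$, and finitely generated associated subgroups $A$ and $tAt^{-1}$. We may assume $A\ne1$: otherwise replace $(F_0,A)$ by $(F_0*tF_0t^{-1},F_0)$.

Let $\mathcal T$ be the Bass--Serre tree, and call $\psi(g)$ the \emph{level} of the vertex $gF_0$. The subgroup $A$ is quasiconvex, so it has finite height \cite{GMRS}. As $\Lambda$ is torsion free, there is $\kappa\geq 1$ such that a non-trivial element fixes at most $\kappa$ edges of $\mathcal T$.

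The group $\Lambda_k=\psi^{-1}(k\mathbb Z)$ is an HNN extension of the free group
\[
F=\langle t^iF_0t^{-i}\mid 0\le i<k\rangle,
\]
whose stable letter $t^k$ conjugates $A_-=A$ to $A_+=t^kAt^{-k}$. Represent $F$ by a rose $B$, and $A_\pm$ by based immersions of finite connected graphs $C_\pm\to B$. Choose a quotient $C$ of $C_-\sqcup C_+$ with maximal Euler characteristic. By Lemma \ref{quot}, we may take it separated.

\smallskip
{\sc Second step: for large $k$, the graph $C$ has two components.}
Suppose that $C$ is connected, with fundamental group $H<F$. Then $H$ contains $F$-conjugates $A'_\pm$ of $A_\pm$, and
\[
\rk H=1-\chi(C)\le 1-\chi(C_-\sqcup C_+)=2\rk A-1 .
\]
Choose non-trivial elements $a_\pm\in A'_\pm$. They fix vertices of levels $0$ and $k$, and their fixed sets have diameter at most $\kappa$. So for $k>2\kappa$ the element $a_-a_+$ is hyperbolic, and its axis meets the levels $\kappa$ and $k-\kappa$. Let $\mathcal T_H$ be the minimal $H$-invariant subtree. Since $H$ preserves levels, $H\backslash\mathcal T_H$ has at least $k-2\kappa$ edges.

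We claim that every edge of $\mathcal T_H$ has non-trivial stabilizer in $H$. Otherwise, collapsing the other orbits of edges gives a splitting $H=H_1*H_2$ with non-trivial factors, or $H=H_1*\mathbb Z$, in which each $A'_\pm$ is conjugate into some $H_i$. Lift $C_\pm$ to the cover of $B$ associated with that $H_i$. The union of the images is a quotient of $C_-\sqcup C_+$. If one factor $H_i$ is used, its Euler characteristic is at least $1-\rk H_i$. If two are used, it is at least $2-\rk H$. Both numbers exceed $\chi(C)$, which proves the claim.

Now erase from $H\backslash\mathcal T_H$ the vertices of valence $2$ at which both inclusions are onto. By the claim and the choice of $\kappa$, each new edge consists of at most $\kappa$ old ones. Weidmann's theorem gives
\[
k-2\kappa\le\kappa(2\kappa+1)(2\rk A-2),
\]
which fails for large $k$.

\smallskip
{\sc Third step: the complex.}
Fix a large $k$. The two components of $C$ represent subgroups $H_\pm$ with $A_\pm\subset H_\pm\subset F$. Hence $\Lambda_k$ is the fundamental group of a graph of groups with two edges, with edge groups $H_\pm$, and with vertex groups $F$ and
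\[
H_+*_{A_+}t^kH_-t^{-k}.
\]
The latter is a finitely generated subgroup of $\ker\psi$. So it is free, and we represent it by a rose $Q$.

It remains to make $\pi$ surjective. For each edge of $B$, add to $C$ a segment mapping onto it, and add to $Q$ an isolated point to receive this segment. The homotopy type of the double mapping cylinder does not change. Elements of $\mathcal D$ extend to a new sheet by their value at one of its endpoints, and the new cone points have finite valence. So $\pi$ remains separated.
\end{proof}

\section{Flexible connections}\label{s:flex}

Separation says that sheets can be moved independently at the level of $\ell^2$ cochains with trivial coefficients. In this section we obtain the same freedom for flat connections. For a vertex $v$ of $B$, we write $C_v=\pi^{-1}(v)$.

\subsection{Definition and main result}

\begin{definition}{\sc[Flexible connection]}
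A flat connection $\omega$ on a split complex is \emph{flexible} if it lies in a smooth family $\omega_t$ of flat connections, with $t$ near $0$ in some $\mathbb R^d$ and $\omega_0=\omega$, such that
\begin{enumerate}
\item $\omega_t=\omega$ on $Q$;
\item for every $v\in B^0$, the map $t\mapsto(h_t(c))_{c\in C_v}\in\G^{C_v}$ is a submersion at $0$, where $h_t(c)$ is the value of $\omega_t$ on the vertical edge of $c$.
\end{enumerate}
\end{definition}

\begin{theorem}{\sc[Flexibility]}\label{flex}
Let $K$ be a separated split complex in which $B$ has one vertex, and suppose that $\Lambda=\pi_1(K)$ is residually finite. Let $\omega$ be a flat connection with unobstructed holonomy. Then on some connected finite cover of $K$, the lift of $\omega$ is a limit of flexible connections.
\end{theorem}

We need the following combination of \cite[Theorem 1.3]{JZ19} and \cite[Theorem 1.1]{BJZ}.

\begin{theorem}{\sc[Twisted approximation]}\label{twist}
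Let $\Delta$ be a finitely generated group, and let $(\Delta_j)$ be a chain of finite index normal subgroups with trivial intersection. Let $V$ be a finite dimensional real representation of $\Delta$, and let $\mathsf M$ be a matrix over $\mathbb Z\Delta$. Then the rank of $\mathsf M$ in the representation $V\otimes\mathbb R[\Delta/\Delta_j]$, divided by $[\Delta:\Delta_j]$, tends to $\dim V$ times the von Neumann rank of $\mathsf M$.
\end{theorem}

\subsection{Proof of the Flexibility Theorem}

{\sc First step: a sparse set of vertices.}
Consider $\ell^2$ cochains on the universal cover of $K$ that vanish over $Q$, and let $D$ be the coboundary from degree $1$ to degree $2$. It is the direct sum of the operators of Section \ref{s:sheets}, one for each tree over $B$. So it has dense image.

Fix a vertex $\tilde v$ over $B$, and number its vertical edges from $1$ to $m$. By Lemma \ref{sep}(ii), there are $\xi_1,\dots,\xi_m\in\ker D$ such that $\xi_i$ equals $1$ on the $i$-th of these edges and $0$ on the others. For a finite index normal subgroup $\Delta$ of $\Lambda$, let $E$ be the restriction of $1$-cochains to the vertical edges at the vertices of $\Delta\tilde v$. It takes values in $\ell^2(\Delta)^m$, whose standard generators we denote by $\delta_i$.

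Let $\Pi$ be the orthogonal projection onto $E(\ker D)^\perp$. Then
\[
\dim_\Delta E(\ker D)^\perp=\sum_i\|\Pi\delta_i\|^2\le\sum_i\|\delta_i-E\xi_i\|^2 .
\]
The $\xi_i$ are square summable, and $\Delta\setminus\{1\}$ can be made to avoid any finite set. So we can choose $\Delta$ for which the last sum is less than $1/\dim\g$. The von Neumann rank of the pair $(D,E)$ is the sum of those of $D$ and of $E|_{\ker D}$. Hence $(D,E)$ is a matrix over $\mathbb Z\Delta$ whose von Neumann corank is less than $1/\dim\g$.

\smallskip
{\sc Second step: a finite cover.}
Let $\Lambda'\subset\Delta$ be a finite index normal subgroup of $\Lambda$, and put $N=[\Delta:\Lambda']$. Let $K'$ be the corresponding cover, with pieces $B',C',Q'$. The image of $\Delta\tilde v$ is a set $S$ of $N$ vertices of $B'$.

For a flat connection $\omega'$ on $K'$, let
\[
D^{\omega'}:C^1(K',Q';\g)\to C^2(K',Q';\g)
\]
be the coboundary twisted by $\operatorname{Ad}\omega'$. For a vertex $v$ of $B'$, let $E_v$ be the restriction to the vertical edges at $v$. By Theorem \ref{twist}, we can choose $\Lambda'$ so that
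\begin{equation}\label{corank}
\dim\operatorname{coker}\big(D^{\omega'},(E_v)_{v\in S}\big)<N
\end{equation}
holds when $\omega'$ is the lift of $\omega$.

\smallskip
{\sc Third step: a generic connection.}
Consider the map that sends a connection on $K'$ to its products around the $2$-cells. At a flat connection, its differential is the twisted coboundary of $K'$. Since $K'$ is aspherical and $H^2(\Lambda';\g)=0$, this map is a submersion at the lift of $\omega$. The flat connections at which it is a submersion form a real analytic manifold. Let $\mathcal U$ be the component containing the lift of $\omega$. The deck group fixes this lift, so it preserves $\mathcal U$.

There is an open dense subset $\mathcal U_0\subset\mathcal U$ on which each of the operators $D^{\omega'}$, $(D^{\omega'},E_v)$ and $(D^{\omega'},(E_v)_{v\in S})$ attains its maximal rank over $\mathcal U$. Let $\omega'\in\mathcal U_0$. Then \eqref{corank} holds.

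Call a vertex $v$ \emph{good} if $E_v$ maps $\ker D^{\omega'}$ onto $\g^m$. If $v$ is not good, there are linear forms $\ell_v\ne0$ and $\ell'_v$ with $\ell_vE_v=\ell'_vD^{\omega'}$. For distinct vertices of $S$, these relations are linearly independent. So \eqref{corank} shows that some vertex of $S$ is good. Now $v$ is good exactly when $\rk(D^{\omega'},E_v)=\rk D^{\omega'}+m\dim\g$. The deck group is transitive on the vertices of $B'$, so the maximal rank of $(D^{\omega'},E_v)$ over $\mathcal U$ does not depend on $v$. Hence every vertex is good.

Finally, consider the map on $\mathcal U_0$ that restricts a connection to $Q'$. The kernel of its differential at $\omega'$ is $\ker D^{\omega'}$, so it has constant rank. Its fibre through $\omega'$ is therefore a submanifold tangent to $\ker D^{\omega'}$. A chart of this fibre shows that $\omega'$ is flexible. \qed

\section{Tiles, chains and umbrellas}\label{s:tiles}

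We now introduce the building blocks and prove two lemmas that cancel boundaries. The first uses separation and the second uses flexibility.

\begin{center}
\fbox{In Sections \ref{s:tiles} to \ref{s:glue}, $K$ is a separated split complex and $\omega$ is flexible.}
\end{center}

Constants may depend on $K$, on the family $\omega_t$ and on $Y$. We write $h=h_0$ and $g_c(t)=h_t(c)h(c)^{-1}$. Suppose that an edge of $C$ from $c$ to $c'$ maps to the edge $e$ of $B$ and to the path $\gamma$ of $Q$. Flatness gives
\begin{equation}\label{square}
\omega(e)h(c')=h(c)\omega(\gamma),\qquad \omega_t(e)g_{c'}(t)=g_c(t)\omega(e).
\end{equation}

\subsection{Functions near the diagonal}\label{near}
Let $I$ be a non-empty finite set. A \emph{step function} on $Y^I$ is a finite linear combination of indicators of products of Borel sets. The \emph{width} of a point of $Y^I$ is the diameter of its set of coordinates. A function has width at most $r$ if it vanishes at all points of larger width. Norms are supremum norms, and marginals are taken with respect to $\mu$.

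Fix $r_Y>0$ much smaller than the convexity radius of $Y$. The \emph{fluxes} of a function $s$ of width at most $r_Y$ are the numbers
\[
\int_{Y^I}s(y)\Big(\int_{y_i}^{y_j}\beta\Big)\,d\mu^{I}(y),
\]
where $i,j\in I$, the $1$-form $\beta$ is closed, and the inner integral is taken along the short geodesic.

\begin{definition}{\sc[Neutral and elementary functions]}
A function is \emph{neutral} if its one-variable marginals are constant and its fluxes vanish. A step function is \emph{$a$-elementary} if it is supported in $O^I$ for some ball $O$ of radius $a$, and if there are two variables such that integrating out either one gives zero.
\end{definition}

\subsection{Tiles and chains}
A \emph{tile} at $v\in B^0$ is a point of $Y^{C_v}$. For an oriented edge $e$ starting at $v$, let $C_e\subset C_v$ be the non-empty set of origins of lifts of $e$. A \emph{face} on $e$ is a point of $Y^{C_e}$. Following the lifts of $e$ identifies $C_e$ with $C_{\bar e}$. Multiplying all coordinates by $\omega(e)$ then gives a measure preserving bijection
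\[
J_e:Y^{C_e}\to Y^{C_{\bar e}},\qquad J_{\bar e}=J_e^{-1}.
\]

A \emph{$2$-chain} is a family $s=(s_v)$ of bounded Borel functions on the spaces $Y^{C_v}$. We write $s_e$ for the marginal of $s_{e_-}$ on $Y^{C_e}$. A \emph{$1$-chain} is a family $\sigma=(\sigma_e)$ of bounded Borel functions on the spaces $Y^{C_e}$ with $\sigma_{\bar e}\circ J_e=-\sigma_e$. The \emph{boundary} of $s$ is given by
\[
(\partial s)_e=s_e-s_{\bar e}\circ J_e .
\]
The terms of paragraph \ref{near} apply to chains componentwise. For a function $\tau$ on $Y^{C_e}$, let $[\tau]_e$ be the $1$-chain supported on $\{e,\bar e\}$ whose component on $e$ is $\tau$. Thus $\partial s=\sum_e[s_e]_e$, the sum being over oriented edges.

\subsection{Propagating a face}
Lift an oriented edge $e$ to the universal cover $T$ of its component of $B$, and let $T_e$ be the side of $e$ containing $v=e_-$. The sets $C_x$ and $C_{e'}$ attached to a vertex $x$ or an edge $e'$ of $T$ index the sheets containing it.

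Let $U\subset T_e$ be a subtree containing $v$. Give each sheet $P$ meeting $U$ a \emph{position} $y_P\in Y$. These positions determine a tile $(y_P\,\omega([v,x]))_{P\ni x}$ at each vertex $x$ of $U$. Along each edge of $U$, the faces of the two adjacent tiles correspond under $J$.

Now let $U$ be finite and let $\tau$ be a step function on $Y^{C_e}$. Choose a step probability density $w_P$ on $Y$ for each sheet that meets $U$ and does not contain $e$. Push the density $\tau\otimes\bigotimes w_P$ forward to the tiles at each vertex of $U$, project to $B$, and add the results. We obtain a step $2$-chain $s$. The contributions of the edges of $U$ to its boundary cancel, so
\begin{equation}\label{prop}
\partial s=[\tau]_e+\sum_{e'}[\tau_{e'}]_{e'},\qquad \|s\|\le|U^0|\,\|\tau\|\prod\|w_P\| .
\end{equation}
Here $e'$ runs over the edges other than $e$ that leave $U$, and $\tau_{e'}$ is the push-forward of the same density to the faces on $e'$.

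\begin{lemma}{\sc[Filling]}\label{fill}
There is $L$ such that for every $a>0$ there is $M$ with the following property. If $\tau$ is $a$-elementary on $Y^{C_e}$, then $[\tau]_e=\partial s$ for a step $2$-chain $s$ of width at most $La$, with zero one-variable marginals and with $\|s\|\le M\|\tau\|$.
\end{lemma}

\begin{proof}
The two distinguished variables correspond to distinct sheets $P_1,P_2$ containing $e$. Take $U=T_e\cap P_1\cap P_2$, which has at most $n_0$ vertices by Lemma \ref{sep}. Let every $w_P$ be the uniform density on the ball $O$. Each edge $e'$ in \eqref{prop} fails to lie in $P_1$ or fails to lie in $P_2$. The corresponding variable is integrated out, so $\tau_{e'}=0$. One-variable marginals vanish for the same reason. The bound on the width holds because we translate only along paths of length at most $n_0$.
\end{proof}

\subsection{Umbrellas}
We first show that a narrow face extends to tiles that become narrower and narrower.

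\begin{lemma}{\sc[Decay]}\label{decay}
There are $r_0>0$ and $M_0$ with the following property. Every face on $e$ of width $r\le r_0$ extends to positions of all sheets meeting $T_e$, in such a way that the tiles at distance $n$ from $e_-$ have width at most $M_02^{-n/M_0}r$.
\end{lemma}

\begin{proof}
Let $R_v=\G\backslash\G^{C_v}$ and $R_e=\G\backslash\G^{C_e}$ be the quotients by the diagonal action, with base point $o=[(1,\dots,1)]$. A narrow tile can be written $(yg_c)_c$ with all $g_c$ near $1$. Its \emph{shape} $[(g_c)_c]\in R_v$ is well defined, and its distance to $o$ is comparable to the width. The same holds for faces. For $e$ starting at $v$ we have a submersion $p_e:R_v\to R_e$, and $J_e$ induces a diffeomorphism $R_e\to R_{\bar e}$ preserving base points.

The cotangent space of $R_v$ at $o$ is
\[
W_v=\Big\{\xi\in(\g^*)^{C_v}\ \Big|\ \sum_c\xi_c=0\Big\}.
\]
That of $R_e$ is the subspace $W_e$ of covectors supported on $C_e$. The map $J_e^*:W_{\bar e}\to W_e$ acts sheet by sheet, so it preserves supports.

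By flexibility, $H_v(t)=[(g_c(t))_c]$ defines a submersion to $R_v$ at $0$. We give $W_v$ the Euclidean norm induced by the injection $H_v^*:W_v\to(\mathbb R^d)^*$. By \eqref{square}, we have $J_ep_eH_{e_-}=p_{\bar e}H_{e_+}$. Hence $J_e^*$ is an isometry. Choose a smooth local section $i_e$ of $p_e$, with $i_e(o)=o$, such that $i_e^*$ is the orthogonal projection of $W_v$ onto $W_e$.

Extend the given face to a tile at $e_-$ whose shape is prescribed by $i_e$. Cross each other edge $e'$ starting at $e_-$ by means of $J_{e'}$, and repeat. Since sheets are subtrees, each sheet receives a position exactly once. The shapes of consecutive faces are related by the maps $J_{e'}p_{e'}i_e$.

The transpose of the differential at $o$ of such a map is an isometry followed by an orthogonal projection. It preserves the norm of a covector only if that covector is supported on sheets containing both $e$ and $e'$. Consider a composition of $n_0$ consecutive maps. A covector whose norm it preserves is supported on sheets containing a segment with $n_0+1$ edges. There is at most one such sheet, and the components of the covector sum to zero. So the covector vanishes.

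Each of the finitely many compositions of length $n_0$ therefore has differential of norm less than $1$ at $o$. So they all contract the distance to $o$ by a uniform factor near $o$, and the lemma follows.
\end{proof}

\begin{lemma}{\sc[Umbrella]}\label{umb}
For every $\eps>0$ there is $r_1>0$ such that for every $r>0$ there is $M$ with the following property. If $\sigma$ is a step $1$-chain of width at most $r_1$, there is a non-negative step $2$-chain $u$ of width at most $\eps$ such that $\|u\|\le M\|\sigma\|$ and $\sigma+\partial u$ has width at most $r$.
\end{lemma}

\begin{proof}
Choose $r_1\le r_0$ with $M_0r_1<\eps$. Let $U$ be a ball of large radius about $e_-$ in $T_e$. By Lemma \ref{decay}, every face on $e$ of width at most $r_1$ extends to positions with two properties. The tiles over $U$ have width less than $\eps$. The faces on the other edges leaving $U$, and their images under $J$, have width less than $r$.

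These conditions are open, and the set of faces of width at most $r_1$ is compact. So we can cover this set by finitely many products of open sets, and for each product choose uniform densities $w_P$ on small balls, so that both conditions hold on the whole support.

Split the negative part $\sigma_e^-=\max(-\sigma_e,0)$ into non-negative step functions supported in these products, and propagate each of them. Let $u$ be the sum of the resulting chains over all oriented edges. Antisymmetry gives $\sigma=-\sum_e[\sigma_e^-]_e$, so \eqref{prop} yields the result.
\end{proof}

\section{Tiles can be balanced}\label{s:bal}

The family $\omega_t$ gives a smooth solution of the gluing equations. We replace it by an exact solution that depends only on a finite partition of $Y$.

\subsection{Main result: a balanced step chain}

\begin{theorem}{\sc[Balancing]}\label{bal}
For every $\eps>0$ there is a non-negative step $2$-chain $s$ of width at most $\eps$ such that $\partial s=0$ and all one-variable marginals of $s$ equal $1$.
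\end{theorem}

\begin{lemma}{\sc[Smooth solution]}\label{smooth}
There are continuous non-negative $2$-chains $p$ of arbitrarily small width such that $\partial p=0$ and each $p_v$ is neutral, has integral $1$, and is positive on the diagonal.
\end{lemma}

\begin{proof}
Let $y$ have law $\mu$. Let $t$ be independent of $y$, with a smooth density that has small support and is positive at $0$. The map $(y,t)\mapsto(yg_c(t))_{c\in C_v}$ is a submersion. So the law of this tile has a smooth density $p_v$, which is positive on the diagonal. Its one-variable marginals equal $1$. By \eqref{square}, $J_e$ sends $(yg_c(t))_c$ to $(y\omega_t(e)g_{c'}(t))_{c'}$. The pair $(y\omega_t(e),t)$ has the same law as $(y,t)$, so $\partial p=0$.

Let $\beta$ be a closed $1$-form. View $\xi\in\g$ as a vector field on $Y$, and put $\ell(\xi)=\int\beta(\xi)\,d\mu$. These vector fields preserve $\mu$, so
\[
\ell([\xi,\xi'])=\int\big(\xi\cdot\beta(\xi')-\xi'\cdot\beta(\xi)\big)\,d\mu=0 .
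\]
Since $\g$ is semisimple, $\ell=0$. For fixed $t$, the mean over $y$ of the integral of $\beta$ from $yg_c(t)$ to $yg_{c'}(t)$ is $\ell\big(\log(g_c(t)^{-1}g_{c'}(t))\big)=0$. So the fluxes of $p_v$ vanish.
\end{proof}

\subsection{Proof of the Balancing Theorem}
We use Lemmas \ref{corr} and \ref{dec} of the appendix. We may assume $\eps$ so small that right translation by each $\omega(e)$ takes paths of length at most $\eps$ to paths of length at most $r_Y$. Composition with $J_e$ then preserves neutrality of functions of width at most $\eps$, since translations preserve closed forms.

\smallskip
{\sc Fixing constants.}
Let $r_1$ be given by Lemma \ref{umb}. Take $p$ as in Lemma \ref{smooth}, of width at most $\min(r_1,\eps)$. There are $m_0>0$ and $r_2\in(0,\eps)$ such that $p\ge m_0$ on all tiles of width at most $r_2$. Choose $a\le r_Y$ with $La\le r_2$. Finally let $\eta>0$ be small. The constants implicit in $O(\eta)$ below depend on the previous choices, but not on $\eta$.

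\smallskip
{\sc Discretizing.}
Choose a fine finite partition of $Y$, and replace $p$ by its infimum on each product of cells. We obtain a step chain $s^0$ with $0\le s^0\le p$ and $\|p-s^0\|\le\eta$. Both $s^0_e$ and $s^0_{\bar e}\circ J_e$ lie between $0$ and $p_e$. So $\partial s^0$ has width at most $r_1$ and norm at most $2\eta$.

\smallskip
{\sc Moving the error towards the diagonal.}
Lemma \ref{umb} gives a step chain $u\ge0$, of width at most $\eps$ and norm $O(\eta)$, such that $\partial(s^0+u)$ has width at most $a/10$.

We have $\|s^0+u-p\|=O(\eta)$, and $p$ is neutral of integral $1$. So Lemma \ref{corr} gives a step chain $k$ of norm $O(\eta)$ such that each component of $s^1=s^0+u-k$ is neutral of integral $1$. We prescribe the width of $k$ to be at most $r_2$, and so small that $\partial k$ has width at most $a/10$.

\smallskip
{\sc Cancelling the error.}
Each component of $\partial s^1$ is neutral of integral $0$, and has width at most $a/10$ and norm $O(\eta)$. Apply Lemma \ref{dec} and then Lemma \ref{fill}, for one orientation of each edge. This gives a step chain $k'$ with $\partial k'=\partial s^1$, which has zero one-variable marginals, width at most $r_2$ and norm $O(\eta)$.

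The chain $s=s^0+u-k-k'$ has zero boundary, width at most $\eps$, and one-variable marginals equal to $1$. Wherever $k$ or $k'$ is non-zero, we have $s^0\ge m_0-\eta$. So $s\ge0$ when $\eta$ is small. \qed

\section{Building finite covers and gluing}\label{s:glue}

From a balanced step chain we build a finite cover of $Q$, then a finite cover of $B$, and finally we make their boundaries agree.

\subsection{Main result}

\begin{theorem}{\sc[Gluing]}\label{glue}
The holonomy of a flexible connection on a separated split complex is approximable in $\Gamma$.
\end{theorem}

Fix $\eps>0$ and let $s$ be given by Theorem \ref{bal}. Choose a finite Borel partition $\mathcal A$ of $Y$, with cells of diameter at most $\eps$, such that each $s_v$ is constant on every set
\[
\prod_{c\in C_v}A_c\,h(c)^{-1},\qquad A_c\in\mathcal A .
\]
Let $R\ge1$ bound the lengths of the images under $q$ of the edges of $C$.

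\subsection{A cover of $Q$}

\begin{lemma}{\sc[Finite model]}\label{model}
There are a finite cover $Z\to Q$, a positive locally constant weight $\nu$ on $Z$, and labels $A(z)\in\mathcal A$ for $z\in Z^0$, with the following properties.
\begin{enumerate}
\item For $x\in Q^0$ and $A\in\mathcal A$, the vertices over $x$ labelled $A$ have total weight $\mu(A)$.
\item If a path $\gamma$ of length at most $R$ lifts to a path from $z$ to $z'$, then $A(z)\omega(\gamma)$ meets $A(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{type} of $y\in Y$ at $x\in Q^0$ is the function $\tau$ that assigns to each path $\gamma$ of length at most $R$ starting at $x$ the cell containing $y\omega(\gamma)$. Let $n(x,\tau)$ be the measure of the set of points of type $\tau$ at $x$. For one orientation $e$ of each edge, let $n(e,\tau,\tau')$ be the measure of the set of $y$ of type $\tau$ at $e_-$ such that $y\omega(e)$ has type $\tau'$ at $e_+$. Then
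\[
\sum_{\tau'}n(e,\tau,\tau')=n(e_-,\tau),\qquad\sum_{\tau}n(e,\tau,\tau')=n(e_+,\tau').
\]
The non-negative solutions of this finite system form a rational polyhedral cone. So $n=\sum\nu_in_i$, a finite sum in which $\nu_i>0$ and the $n_i$ are non-negative integer solutions.

Each $n_i$ yields a finite cover of $Q$ with $n_i(x,\tau)$ vertices of type $\tau$ over $x$, and $n_i(e,\tau,\tau')$ edges from type $\tau$ to type $\tau'$ over $e$. Give this cover the weight $\nu_i$, and let $Z$ be the disjoint union of these covers. Label each vertex by the value of its type on the trivial path. Then (i) holds.

Along an edge of $Z$ from type $\tau$ to type $\tau'$, traversed in either direction and lying over $e$, we have $\tau(e\gamma)=\tau'(\gamma)$ whenever $|\gamma|<R$. So in (ii), $A(z')$ is the value on $\gamma$ of the type of $z$. This type is realized by a point of $Y$, which proves (ii).
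\end{proof}

\subsection{A cover of $B$}
A \emph{discrete tile} at $v$ is a tuple $\mathbf z=(z_c)_{c\in C_v}$, where $z_c\in Z^0$ lies over $q(c)$. Its weight is
\[
W(\mathbf z)=s_v\Big(\prod_cA(z_c)h(c)^{-1}\Big)\cdot\prod_c\nu(z_c).
\]
A \emph{discrete face} on $e$ is such a tuple indexed by $C_e$. Each edge of $C$ over $e$ maps to a path in $Q$. Lifting these paths to $Z$ gives a bijection from discrete faces on $e$ to discrete faces on $\bar e$, which we call \emph{transport}. We have two families of equations.
\begin{itemize}
\item[(a)] The discrete tiles extending a given discrete face on $e$ have the same total weight as those extending its transport.
\item[(b)] For $c\in C^0$ and $z$ over $q(c)$, the discrete tiles with $z_c=z$ have total weight $\nu(z)$.
\end{itemize}
Indeed, by Lemma \ref{model}(i), the first total in (a) is the value of $s_e$ on $\prod_{c\in C_e}A(z_c)h(c)^{-1}$, multiplied by $\prod_{c\in C_e}\nu(z_c)$. Transport preserves the second factor. By Lemma \ref{model}(ii) and \eqref{square}, $J_e$ sends some point of this product of cells into the product attached to the transported face. So (a) follows from $\partial s=0$. Similarly, (b) holds because the one-variable marginals of $s$ equal $1$.

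Equations (a) and (b) form a finite homogeneous system with integer coefficients. Its unknowns are the non-zero weights $W(\mathbf z)$ and the values of $\nu$ on the components of $Z$. It has a positive real solution, hence a positive integer solution, which we again denote by $(W,\nu)$.

Take $W(\mathbf z)$ vertices over $v$ for each discrete tile $\mathbf z$ at $v$. By (a), we can join these vertices by a bijection over each edge of $B$ so that faces match under transport. This gives a finite cover $\widehat B\to B$. Put
\[
\widehat C=\widehat B\times_BC,\qquad Z_C=Z\times_QC .
\]
The rule $(\mathbf z,c)\mapsto(z_c,c)$ defines a map $\widehat C\to Z_C$ of covers of $C$. By (b), its degree is $\nu$.

\subsection{Matching the boundaries}
We use the following consequence of Wise's Malnormal Special Quotient Theorem \cite{Wise}; see \cite[Theorem 1.4]{She}.

\begin{theorem}\label{msqt}
Let $H_1,\dots,H_n$ be a malnormal collection of finitely generated subgroups of a finitely generated free group $F$. There are finite index subgroups $\dot H_i<H_i$ with the following property. For any finite index normal subgroups $N_i\lhd H_i$ contained in $\dot H_i$, some finite index normal subgroup of $F$ meets each $H_i$ exactly in $N_i$.
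\end{theorem}

Over each component of $\widehat B$, the components of $\widehat C$ give a malnormal collection. Indeed, a non-trivial element preserving two distinct sheets would have its axis in both, contrary to Lemma \ref{sep}(i).

For each component $Z_0$ of $Z$, choose a connected regular finite cover $Z_0^\dagger$. Let $E$ be a component of $Z_C$ mapping to $Z_0$. All components of the pullback of $Z_0^\dagger$ to $E$ are copies of a single regular cover $E^\dagger\to E$. The map $E\to Z_0$ is $\pi_1$-injective, and finitely generated subgroups of free groups are separable by M.~Hall's theorem. So we can choose $Z_0^\dagger$ such that, for every $E$ and every component $\widehat E$ of $\widehat C$ over $E$, the group $\pi_1(E^\dagger)$ lies in the subgroup $\dot H$ of $\pi_1(\widehat E)$ given by Theorem \ref{msqt}.

That theorem now gives a regular finite cover of each component of $\widehat B$, in which every component over such an $\widehat E$ is a copy of $E^\dagger$. Let $n$ be a common multiple of the degrees of these covers and of the covers $Z_0^\dagger\to Z_0$. Taking disjoint unions of copies, we obtain covers $B^*\to\widehat B$ of degree $n$ and $Z^*\to Z$ of degree $n\nu$.

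Over each $E$, both $B^*\times_BC$ and $Z^*\times_QC$ are unions of copies of $E^\dagger$ of total degree $n\nu$. So they are isomorphic as covers of $Z_C$. Gluing $B^*$ to $Z^*$ by a cylinder along such an isomorphism gives a finite cover $K^*\to K$.

\subsection{Completion of the proof}
Choose a point $y(z)\in A(z)$ for each $z\in Z^0$. On a vertex of $Z^*$ over $z$, put $f=y(z)$. On a vertex of $B^*$ over a discrete tile $\mathbf z$, put $f=y(z_c)h(c)^{-1}$ for some index $c$.

We check that $f$ is an $O(\eps)$-section, with a constant depending only on $K$ and $\omega$. On edges over $Q$, this follows from Lemma \ref{model}(ii). On vertical edges, it holds because $s_v$ is positive at the tile $(y(z_c)h(c)^{-1})_c$, which therefore has width at most $\eps$. Every edge over $B$ lies on a $2$-cell whose other sides are at most $R+2$ edges of these two kinds. So the estimate for it follows from flatness.

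Finally, take the base point in $Q$. Every cell of positive measure labels a vertex over it, and the union of these cells is dense. So $f$ sends the fibre to an $\eps$-dense set. By paragraph \ref{flat}, Theorem \ref{glue} is proved. \qed

\section{Wrap up: proofs of the main theorems}\label{s:wrap}

We first assemble the preceding results, and then apply them to Kleinian groups.

\subsection{Proof of Theorem \ref{B}}
By Lemma \ref{elem}(ii), we may pass to finite index subgroups. So by Theorem \ref{split} we may assume that $\Lambda$ is free-by-cyclic, and is the fundamental group of a separated split complex in which $B$ has one vertex. Finitely generated free-by-cyclic groups are residually finite \cite{Bau}. By Theorems \ref{flex} and \ref{glue}, the restriction of $\rho$ to some fixed finite index subgroup is a limit of approximable representations. We conclude by Lemma \ref{elem}(i) and (ii). \qed

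\subsection{Kleinian groups}

\begin{lemma}\label{klein}
Let $\Lambda<\PSL$ be torsion free, non-elementary and convex cocompact of infinite covolume. Then $\Lambda$ is hyperbolic, locally quasiconvex and virtually free-by-cyclic. Moreover $H^2(\Lambda;\operatorname{Sym}^{2j}\mathbb C^2)=0$ for all $j\ge1$.
\end{lemma}

\begin{proof}
The group is hyperbolic because it is convex cocompact. By a theorem of Thurston \cite[Proposition 7.1]{Mor}, its finitely generated subgroups are geometrically finite, hence quasiconvex.

By Brooks \cite{Bro}, a quasiconformal deformation of $\Lambda$ lies in a uniform lattice. By Agol \cite{Agol}, this lattice virtually fibres over the circle. The limit set of the fibre group is the whole sphere, so our subgroup meets the fibre group with infinite index, hence in a free group. Thus $\Lambda$ is virtually free-by-cyclic or virtually free, and the second case is contained in the first.

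Let $N$ be the compact manifold with interior $\Lambda\backslash\HH$, and let $V=\operatorname{Sym}^{2j}\mathbb C^2$. Menal-Ferrer and Porti \cite[Theorem 0.1]{MFP} show that $H^2(N;V)\to H^2(\partial N;V)$ is an isomorphism. Each boundary component has non-elementary holonomy, so $H^0(\partial N;V)=0$. Since $V$ is self-dual, Poincar\'e duality gives $H^2(\partial N;V)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
By Selberg's lemma we may assume that $\Lambda$ is torsion free. An elementary $\Lambda$ is virtually contained in a Schottky group of rank $2$, so we may also assume that $\Lambda$ is non-elementary. Lemma \ref{klein} applies to all finite index subgroups, and $\g=\operatorname{Sym}^2\mathbb C^2$. So the inclusion of $\Lambda$ is approximable by Theorem \ref{B}.

Choose a closed convex $\Lambda$-invariant set $\Omega\subset\HH$ with smooth boundary and compact quotient, by smoothing a neighbourhood of the convex core. Choose a smooth compactly supported function $b\ge0$ with $\sum_\lambda b(\lambda^{-1}x)=1$ near $\Omega$. Take $(\Lambda',\theta,\Phi)$ from Lemma \ref{elem}(iii), for a large finite set $S$ and a small error $\eta$. In the hyperboloid model, define $\Psi(x)$ for $x\in\Omega$ by normalizing the vector
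\[
\sum_{\lambda\in\Lambda}b(\lambda^{-1}x)\,\Phi(\lambda)\lambda^{-1}x .
\]
Then $\Psi$ is $\theta$-equivariant. For every $\lambda_0$, the map $\Phi(\lambda_0)^{-1}\Psi\lambda_0$ is given by the same formula, with $\Phi(\lambda)$ replaced by $\Phi(\lambda_0)^{-1}\Phi(\lambda_0\lambda)$. On a fixed compact fundamental set only finitely many $\lambda$ contribute, and we take $S$ to contain them. There this map is $O(\eta)$-close to the identity in the $C^2$ topology, uniformly in $\lambda_0$.

So $\Psi$ is an immersion of $\Omega$ that distorts lengths by a factor $1+O(\eta)$. Let $\mathcal S\ge0$ be the shape operator of $\partial\Omega$, and let $\mathcal S'$ be the pullback of that of its image. Then $\|\mathcal S'-\mathcal S\|=O(\eta)$.

Extend $\Psi$ by sending outward normal rays isometrically to outward normal rays. At distance $t$, a vector $\xi$ tangent to $\partial\Omega$ gives normal Jacobi fields of lengths
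\[
|(\cosh t+\sinh t\,\mathcal S)\xi|\qquad\text{and}\qquad|d\Psi(\cosh t+\sinh t\,\mathcal S')\xi|
\]
in the source and in the target. The first is at least $|\xi|\cosh t$. So their ratio is $1+O(\eta)$, uniformly in $t$.

For small $\eta$, the equivariant map $\Psi:\HH\to\HH$ is thus a local homeomorphism which is locally $(1+\eps)$-bi-Lipschitz. By completeness it is a covering map, hence a $(1+\eps)$-bi-Lipschitz homeomorphism. It conjugates $\Lambda'$ to $\theta(\Lambda')\subset\Gamma$. \qed

\subsection{Proof of Theorem \ref{A}}
We may assume that all manifolds are orientable. In the first case, $\Lambda$ is convex cocompact of infinite covolume. In the second case, by \cite{CG,Canary}, it is either of this kind or virtually a closed surface group, which we realize as a Fuchsian group. Theorem \ref{C} applies in each case. \qed

\subsection{Proof of Theorem \ref{D}}
Assume that $\Lambda$ is torsion free, and let $\rho$ be its inclusion followed by the principal homomorphism $\PSL\to\G$. By Kostant's theorem, $\g$ is a sum of modules $\operatorname{Sym}^{2j}\mathbb C^2$ with $j\ge1$. So $\rho$ is approximable, by Lemma \ref{klein} and Theorem \ref{B}. It is also Borel Anosov \cite{GW}.

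We use two results of Kapovich--Leeb--Porti \cite{KLP}. First, a representation is Anosov if and only if its orbit map sends geodesics to uniform Morse quasigeodesics. Second, given Morse constants, there is a length $\ell$ such that any path whose subpaths of length $\ell$ are Morse with these constants is uniformly Morse.

Relax the Morse constants of $\rho$ slightly, take the corresponding $\ell$, and apply Lemma \ref{elem}(iii) with $S$ the ball of radius $\ell$ and a small error. On each geodesic segment of length $\ell$, the map $\Phi$ is close to a left translate of $\rho$. Hence $\Phi$ sends geodesics to uniform Morse quasigeodesics. So $\theta:\Lambda'\to\Gamma$ is Borel Anosov. Its kernel is finite, hence trivial. \qed

\section{Appendix: functions near the diagonal}

We prove the two lemmas used in Section \ref{s:bal}. They concern only the closed connected manifold $Y$ and a finite set $I=\{1,\dots,m\}$.

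In each proof we fix a finite partition of $Y$ into Borel cells of positive measure. For a cell $b$, put $\delta_b=\mathbf 1_b/\mu(b)$. We write $\langle b,b'\rangle_i$ for the tensor product with factor $\delta_{b'}-\delta_b$ in the variable $i$ and factor $\delta_b$ in every other variable.

\subsection{Correcting marginals and fluxes}

\begin{lemma}{\sc[Correction]}\label{corr}
For every $r\in(0,r_Y]$ there is $M$ with the following property. Let $s$ and $p$ have width at most $r_Y$, where $s$ is a step function and $p$ is neutral of integral $1$. Then there is a step function $k$ of width at most $r$ such that $\|k\|\le M\|s-p\|$ and $s-k$ is neutral of integral $1$.
\end{lemma}

\begin{proof}
Fix closed forms representing a basis of $H^1(Y;\mathbb R)$. The \emph{data} of a function are its one-variable marginals, together with its fluxes against these forms from the variable $1$ to each other variable. A function with the same data as $p$ is neutral. Indeed, fluxes of exact forms vanish when the marginals agree, and integrals of closed forms around small triangles vanish. So we look for a function $k$ with the same data as $s-p$.

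Take cells of diameter at most $r/3$. For each $i$ and each cell $b$, let $f$ be the restriction to $b$ of the $i$-th marginal of $s-p$, minus its mean on $b$. Put into $k$ the tensor product of $f$, in the variable $i$, with copies of $\delta_b$.

The data still to be realized have size $O(\|s-p\|)$. They lie in a fixed finite dimensional space, since the marginals are now constant on cells and have equal integrals. It is therefore enough to realize each vector of this space by some step function of width at most $r$.

The functions $\delta_b^{\otimes I}$ realize the first marginal. Call two cells adjacent if their distance is less than $r/3$. For $i\neq1$ and adjacent $b,b'$, the function $\langle b,b'\rangle_i$ affects only the $i$-th marginal and the fluxes from $1$ to $i$. Since $Y$ is connected, these functions realize any $i$-th marginal of integral zero that is constant on cells. Their sum along a loop of adjacent cells has zero marginals, and its fluxes are the periods of that loop. Such loops span $H_1(Y;\mathbb R)$, so all fluxes can be realized too.
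\end{proof}

\subsection{Decomposing a neutral function}

\begin{lemma}{\sc[Decomposition]}\label{dec}
For every $a\in(0,r_Y]$ there is $M$ with the following property. Every neutral step function $\sigma$ of integral $0$ and width at most $a/10$ is a sum of at most $M$ functions that are $a$-elementary and have norm at most $M\|\sigma\|$.
\end{lemma}

\begin{proof}
Put $a'=a/10$ and take cells of diameter at most $a'$. Write $\equiv$ for equality modulo sums of $a$-elementary functions. These functions are neutral of integral $0$, because closed forms are exact on small balls.

Suppose that $f$ is a step function of integral zero, and that its support and the cells $b_j,b'_j$ lie in one ball of radius $a$. Changing one factor at a time gives
\begin{equation}\label{move}
f\otimes\bigotimes_{j\ne i}\delta_{b_j}\equiv f\otimes\bigotimes_{j\ne i}\delta_{b'_j},
\end{equation}
where $f$ is in the variable $i$. This uses fewer than $m$ elementary terms, each of norm $O(\|f\|)$.

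\smallskip
{\sc First step: reduction to a finite dimensional space.}
We use Hoeffding's decomposition. Let $\mathbb E_i$ be the operator that averages over cells in the variable $i$. For each box $\mathbf b=b_1\times\dots\times b_m$ on which $\sigma$ is not identically zero, expand
\[
\sigma\mathbf 1_{\mathbf b}=\prod_i\big(\mathbb E_i+(1-\mathbb E_i)\big)(\sigma\mathbf 1_{\mathbf b}).
\]
The terms with at least two factors $1-\mathbb E_i$ are elementary. The term with the single factor $1-\mathbb E_i$ has the form $f_i^{\mathbf b}\otimes\bigotimes_{j\ne i}\delta_{b_j}$, where $f_i^{\mathbf b}$ is supported on $b_i$ and has integral zero. By \eqref{move}, we may replace every $\delta_{b_j}$ in it by $\delta_{b_i}$. The sum of the $f_i^{\mathbf b}$ over the boxes with a given $b_i$ is zero, since the $i$-th marginal of $\sigma$ vanishes. Hence
\[
\sigma\equiv\bar\sigma=\sum_{\mathbf b}m_{\mathbf b}\bigotimes_i\delta_{b_i},\qquad m_{\mathbf b}=\int_{\mathbf b}\sigma .
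\]
This uses a bounded number of elementary terms, each of norm $O(\|\sigma\|)$.

The function $\bar\sigma$ is neutral of integral $0$, is constant on boxes, and has width at most $3a'$. Such functions form a fixed finite dimensional space. So it suffices to prove that each of them is $\equiv0$; the bounds then follow by choosing a basis.

\smallskip
{\sc Second step: homology.}
Write $\delta_{b_i}=\delta_{b_1}+(\delta_{b_i}-\delta_{b_1})$ and expand. The terms $\delta_{b_1}^{\otimes I}$ cancel, because the first marginal vanishes. So
\[
\bar\sigma\equiv\sum_{i\ne1}\sum_{\mathbf b}m_{\mathbf b}\langle b_1,b_i\rangle_i .
\]
Fix $i$ and choose a point $x_b$ in each cell $b$. The chain of short geodesics $z=\sum m_{\mathbf b}[x_{b_1},x_{b_i}]$ is a cycle, since the marginals vanish. The period of a closed form on $z$ differs from the corresponding flux of $\bar\sigma$ by integrals of functions of one variable against $\bar\sigma$. So all periods vanish, and $z$ is a real boundary. By subdivision, it bounds a chain of singular triangles of diameter less than $4a'$.

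To a singular $1$-simplex starting in $b$ and ending in $b'$, assign the function $\langle b,b'\rangle_i$. If $b,b',b''$ contain the vertices of one of our triangles, \eqref{move} gives
\[
\langle b,b'\rangle_i+\langle b',b''\rangle_i\equiv\langle b,b''\rangle_i .
\]
So the function assigned to $z$ is $\equiv0$. Summing over $i$ gives $\bar\sigma\equiv0$.
\end{proof}

\end{document}
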